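\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}

\begin{document}
\title{On the asymptotic size of the inelasticity in the kink-kink collision\\ for the $\phi^6$ model with low speed}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the collision of two kinks of the $\phi^6$ model with a low speed $v$. Moutinho proved that the remainder and the change of speed are $O(v^k)$ for every $k$. We determine their asymptotic behavior. There are integers $n\geq1$ and $j\geq0$, independent of $v$, such that the remainder has exact order $v^{2j}e^{-S_n(v)}$ and the loss of speed is $(K+o(1))v^{4j-1}e^{-2S_n(v)}$ with $K>0$. Here $S_n(v)=\frac{\pi}{2v}+\frac{n^2\pi^3}{4v\ln^2v}+\cdots$ is an explicit integral. To leading order, the radiation is the $n$-th standing wave between the two kinks. We do not determine the two integers. The proof uses solutions in complex time, holomorphic dependence on the energy, and a count of nodal lines which shows that a Stokes constant is nonzero.
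\end{abstract}

\section{Introduction}
\subsection{Background}
Let $U(\phi)=\phi^2(1-\phi^2)^2$. The $\phi^6$ model is the equation
\begin{equation}\label{nlw}
\partial_t^2\phi-\partial_x^2\phi+U'(\phi)=0,\qquad (t,x)\in\mathbb R\times\mathbb R .
\end{equation}
Its kinks are $H_{0,1}(x)=(1+e^{-2\sqrt2x})^{-1/2}$ and $H_{-1,0}(x)=-H_{0,1}(-x)$. For $|v|<1$ and $y\in\mathbb R$, we set
\[
H_{v,y}(x)=H_{0,1}\Big(\frac{x-y}{\sqrt{1-v^2}}\Big)+H_{-1,0}\Big(\frac{x+y}{\sqrt{1-v^2}}\Big),\qquad
\vec H_{v,y}=(H_{v,y},\,v\,\partial_yH_{v,y}).
\]
\begin{definition}
A traveling kink-kink with speed $v\in(0,1)$ is a solution of \eqref{nlw} such that $(\phi,\partial_t\phi)(t)-\vec H_{v,vt}$ decays exponentially in $H^1\times L^2$ as $t\to+\infty$.
\end{definition}
Chen and Jendrej \cite{CJ} proved that this solution exists and is unique. It is odd in $x$. For small $v$, Theorem 6.1 of \cite{M3} (in the arXiv numbering) gives
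\begin{equation}\label{pure}
\|(\phi,\partial_t\phi)(t)-\vec H_{v,vt}\|_{H^1\times L^2}\le e^{-vt}\qquad\text{for } t\geq 4v^{-1}\ln(1/v).
\end{equation}
The collision problem is to describe $\phi$ for negative times. Building on \cite{M1,M2}, Moutinho proved in Theorem 1.2 of \cite{M3} that, for every $k$ and $\theta\in(0,1)$, for small $v$ and for $t\le-v^{-1}\ln^{2-\theta}(1/v)$, the solution consists of two kinks with speed $v+O(v^k)$ and a remainder of size $O(v^k)$. The true size of these two errors was left open. This contrasts with the quartic gKdV equation, where Martel and Merle \cite{MM} found a defect of polynomial size. Numerical results on the $\phi^6$ collision are in \cite{GKL}, and the asymptotic stability of one kink is proved in \cite{KMMV}.

Effects beyond all orders are usually computed by continuing the solution to a complex singularity of the limiting motion, as in the work of Segur and Kruskal \cite{SK} and of Lazutkin and Gelfreich \cite{Ge}. The closest rigorous result for a wave equation is the theorem of Gomide, Guardia, Seara and Zeng \cite{GGSZ} on small breathers. Their formula contains a Stokes constant, which they prove to be nonzero for generic nonlinearities. For exponential upper bounds on slow manifolds in the spirit of Neishtadt, see \cite{KW}.

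We follow the same strategy, with one new difficulty. The vacuum between the kinks is lighter than the vacuum outside, so the kinks enclose a cavity with many trapped modes. Such modes were found by Dorey, Mersh, Roma\'nczukiewicz and Shnir \cite{DMRS} for antikink-kink pairs. As $v\to0$, their number grows and their frequencies merge. Hence there are infinitely many Stokes constants with the same leading exponential rate. We prove that they do not all vanish, and that one fixed mode dominates for all small $v$.

\subsection{Main Results}
For $0\le q<\sqrt3$ and $\kappa=\sqrt{3-q^2}$, the reflection phase of a kink is the continuous function
\[
\vartheta(q)=\arg\frac{-\Gamma(1+iq)}{\Gamma\big(\frac{\kappa+5+iq}2\big)\Gamma\big(\frac{\kappa-3+iq}2\big)},\qquad\vartheta(0)=0 .
\]
It is odd and analytic near $0$. For real $m>0$ and large $\ell$, we define
\[
\omega_m(\ell)=\sqrt{1+q^2},\qquad\text{where } q\approx m\pi/\ell\text{ solves } q\ell+\vartheta(q)=m\pi .
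\]
For $n\in\mathbb N$, we set
\begin{equation}\label{action}
S_n(v)=\int_{R_1}^{\pi/(2v)}\omega_n\Big(\ln\frac{2\sqrt2\sin(v\sigma)}{v}\Big)\,d\sigma
=\frac\pi{2v}\bigg(1+\frac{n^2\pi^2}{2\big(\ln\frac{\sqrt2}v+\vartheta'(0)\big)^2}+O\Big(\frac1{\ln^4v}\Big)\bigg).
\end{equation}
Here $R_1$ is a large constant. Another choice of $R_1$ changes $S_n$ by a constant plus $o(1)$.

\begin{theorem}\label{main}
There exist integers $n\geq1$, $j\geq0$ and constants $K,C>0$ with the following property. Let
\[
\delta(v)=v^{2j}e^{-S_n(v)},
\]
let $v>0$ be small, and let $\phi$ be the traveling kink-kink with speed $v$. For $t\le-4v^{-1}\ln(1/v)$ we have
\[
(\phi,\partial_t\phi)(t)=\vec H_{-v_f(t),y(t)}+\vec r(t),
\]
where $\vec r$ is symplectically orthogonal to the family $\vec H_{v,y}$ at this point. For some $e_v\in(0,\ln\frac8{v^2})$,
\begin{equation}\label{upper}
\norm{\vec r(t)}_{H^1\times L^2}+\frac{|y(t)-e_v+vt|}{|t|}\le C\delta(v)+e^{-v|t|},\qquad
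|v-v_f(t)|\le C\frac{\delta(v)^2}{v}+e^{-v|t|}.
\end{equation}
Uniformly for $-v^{-3}\le t\le-4v^{-2}$,
\begin{equation}\label{sharp}
v-v_f(t)=(K+o(1))\,v^{4j-1}e^{-2S_n(v)},\qquad \norm{\vec r(t)}_{H^1\times L^2}\geq\delta(v)/C .
\end{equation}
Finally, $\sup_{t\le-4v^{-2}}|v-v_f(t)|=(K+o(1))\,v^{4j-1}e^{-2S_n(v)}$.
\end{theorem}

Theorem \ref{main} will follow from a description of the solution at the instant of the collision.

\begin{theorem}\label{profile}
With the same $n$ and $j$, there exist a constant $K'\neq0$ and, for small $v$, a time $t_c$ such that, for $y_c=\frac1{\sqrt2}\ln\frac1v$,
\[
\Big\|\partial_t\phi(t_c,x)-\frac{K'\delta(v)}{\sqrt{y_c}}\sin\Big(\frac{n\pi x}{y_c}\Big)\mathbf 1_{|x|\le y_c}\Big\|_{L^2_x}=o(\delta(v)).
\]
\end{theorem}

\begin{remark}
We expect that $n=1$ and $j=0$. This is equivalent to the non-vanishing of the number $\theta_{1,0}$ of Section \ref{secprofile}, which we have not been able to prove. Both theorems are unconditional, and they imply the explicit bound $\delta(v)\lesssim e^{-S_1(v)}$. The upper bounds hold up to $t=-\infty$, but we do not prove that the lower bounds persist beyond $t=-v^{-3}$.
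\end{remark}

\subsection{Notation}
From now on we multiply $t$ and $x$ by $\sqrt2$, so the nonlinearity becomes $F(\phi)=\phi-4\phi^3+3\phi^5$. The kink is $H(y)=(1+e^{-2y})^{-1/2}$, with $\int H'^2=\frac14$, and we put $V_0=F'(H)$. Let $\gamma=(1-v^2)^{-1/2}$ and $b=\gamma v$. We translate time so that $\phi$ is asymptotic to $H(\gamma x-bt-\ln\frac{\sqrt2}v)$ on $x>0$. In the variable $\sigma=\sigma_*+it$, with $\sigma_*=\pi/(2b)$, the equation is
\begin{equation}\label{ell}
\Delta\phi:=\partial_\sigma^2\phi+\partial_x^2\phi=F(\phi).
\end{equation}

Since all solutions are odd, we work on a half-line with the Dirichlet condition. A \emph{contour} is a curve $\{y+ig(y):y\geq0\}$ with $g(0)=0$, $|g|\le\frac32$, $|g'|\le10^{-3}$ and bounded higher derivatives. The norm $\norm\cdot$ is the $H^1$ norm on the contour, or the corresponding operator norm. The pairing $\ip fg=\int fg\,dx$ is bilinear, and $(f\otimes g)u=\ip ugf$. A \emph{path} is a graph over $\Re\sigma$ in the $\sigma$-plane with slope at most $100$ in modulus. A quantity is \emph{negligible} if it is $O(e^{-A/v})$ for some $A>\pi/2$.

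\subsection{Organization of the manuscript}
In Section \ref{secpre}, we correct an explicit approximate solution to exact solutions of \eqref{ell} on complex domains. Passing above or below the singularity $\sigma=0$ gives two solutions $\phi^\pm$, and their difference is the radiation. In Section \ref{secenergy}, an energy estimate shows that the traveling kink-kink agrees with one of these complex solutions up to a negligible error. In Section \ref{secnodal}, we prove that for $v=0$ the difference $\phi^+-\phi^-$ cannot decay faster than all the cavity modes. In Section \ref{secprofile}, we select $n$ and $j$ and prove Theorem \ref{profile}. In Section \ref{secmain}, we follow the mode in real time and prove Theorem \ref{main}. The Appendix contains the proof of an adiabatic lemma.

\section{Preliminaries}\label{secpre}
\subsection{Approximate solutions}
We allow $E=b^2$ to be a small complex number, with $\gamma=\sqrt{1+E}$. We define
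\[
h=\frac b{\sin b\sigma},\qquad \ell=\frac1\gamma\ln\frac{2\sqrt2\gamma}h,\qquad \nu=\Big(1+\frac{h^2}2\Big)^{-1/2},\qquad\rho=\frac1{|b|+|h|}.
\]
The time scale $\rho$ will always be large, and $|\Im\ell|\le3$. Imitating the two-soliton formula of the sine-Gordon equation, we set
\[
u=\frac{h\sinh\gamma x}{\sqrt2\gamma},\qquad\Phi^0=\frac u{\sqrt{1+u^2}},\qquad\Phi(\sigma,x)=\Phi^0(\sigma,\nu x),\qquad Y=c(\sigma)\Phi(1-\Phi^2),
\]
where $c(\sigma)\approx2$ is chosen so that $\ip YY=1$.

Let $\Omega_\sigma$ be the half-strip $\Re x\geq0$, $|\Im x|\le4$, without the points where both $|\Re(x-\ell)|<1$ and $|\Im(x-\ell)|>\frac\pi2-10^{-3}$. The function $\Phi$ is holomorphic and bounded near $\Omega_\sigma$. All contours are taken in $\Omega_\sigma$. We write
\[
L=-\partial_x^2+F'(\Phi),\quad\tilde L=L+Y\otimes Y,\quad\cL=\partial_\sigma^2-L,\quad\mathcal R=\Delta\Phi-F(\Phi),\quad f^\perp=f-\ip fYY .
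\]

\begin{lemma}\label{approx}
We have $\norm{\Phi-H(\gamma(x-\ell))}\lesssim|h|$, $\norm{F'(\Phi)-V_0(\gamma(x-\ell))}\lesssim|h|^{1.9}$, and $\norm{\partial_\sigma^i\Phi}+\norm{\partial^i_\sigma Y}\lesssim\rho^{-i}$ for $i=1,2$. Moreover,
\begin{gather*}
\norm{\mathcal R}+\norm{\cL Y+2h^2Y+c(\sigma)h^2F(\Phi)}\lesssim\rho^{-2}|h|^{1.9},\\
|\ip{F(\Phi)}Y|+|\ip{F''(\Phi)Y^2}Y|\lesssim\rho^{-1}.
\end{gather*}
\end{lemma}
\begin{proof}
The first bounds follow from $u=e^{\gamma(x-\ell)}-e^{-\gamma(x+\ell)}$, from $|\ell|\lesssim\ln|1/h|$, and from Cauchy's estimates. They also give $c(\sigma)=2\sqrt\gamma+O(|h|^{1.9})$.

Replace $u$ by $u_\lambda=\lambda u$. Since $h'^2=h^4-Eh^2$, we have $\Delta u_\lambda=(1+2h^2)u_\lambda$ and $\nabla u_\lambda\cdot\nabla u_\lambda=(1+h^2)u_\lambda^2+\lambda^2h^2/2$. Therefore
\[
\Delta\Phi^0_\lambda-\nu^{-2}F(\Phi_\lambda^0)=\tfrac32h^2(1-\lambda^2)u_\lambda(1+u_\lambda^2)^{-5/2}.
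\]
At $\lambda=1$ the right side vanishes. Hence, with the derivatives of $\Phi^0$ taken at $(\sigma,\nu x)$,
\begin{equation}\label{residual}
\mathcal R=(1-\nu^2)\Phi^0_{\sigma\sigma}+2\nu'x\Phi^0_{\sigma x}+\nu''x\Phi^0_x+(\nu'x)^2\Phi^0_{xx}=O(|\ell||h|^2\rho^{-2}).
\end{equation}
The derivative at $\lambda=1$ shows that $Y^0=\Phi^0-(\Phi^0)^3$ satisfies $(\Delta-\nu^{-2}F'(\Phi^0))Y^0=-2h^2Y^0-h^2F(\Phi^0)$. The chain rule used in \eqref{residual} then gives the estimate of $\cL Y$. The last line follows from $\int H''H'=\int F''(H)H'^3=0$.
\end{proof}

The direction $Y$ is thus governed by the equation
\begin{equation}\label{slow}
a''=2h^2a,\qquad\text{with solutions }a_1=b\cot b\sigma,\quad a_2=(1-\sigma a_1)/E .
\end{equation}
Their Wronskian is $1$. For $E=0$ they are $1/\sigma$ and $\sigma^2/3$.

\subsection{Auxiliary estimates}
The equation $-f''+V_0f=(1+q^2)f$ is hypergeometric, see \cite{Lo}. With $z=1-H(y)^2$, its solution decaying at $+\infty$ is
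\[
z^{\kappa/2}(1-z)^{iq/2}\,{}_2F_1\big(\tfrac{\kappa+5+iq}2,\tfrac{\kappa-3+iq}2;1+\kappa;z\big).
\]
The connection formula at $z=1$ shows that $0$ is the only eigenvalue of $-\partial_y^2+V_0$. It also shows that a multiple $f(q,y)$ of this solution satisfies
\begin{equation}\label{jost}
f(q,y)=q^{-1}\sin(\vartheta(q)-qy)+O(e^{7\Re y/4})\ \ (\Re y\le0),\qquad f(q,y)=O(|e^{-\kappa y}|)\ \ (\Re y\geq0).
\end{equation}
This holds, with derivatives, for $|\Im y|\le1.3$ and for $q$ either small and complex or in a compact subset of $[0,\sqrt3)$.

\begin{lemma}\label{kernel}
Let $\mu<1$. If $\rho$ is large, then $\tilde L^{-1}$ is uniformly bounded, and $K(\sigma;z)=\frac12\tilde L^{-1/2}e^{-z\tilde L^{1/2}}$ is holomorphic for $|\arg z|<\frac\pi2-0.009$, with $\norm{K(\sigma;z)}\lesssim e^{-\mu\Re z}$.
\end{lemma}
\begin{proof}
We claim that $\|(\tilde L-\lambda)^{-1}\|\lesssim(1+|\lambda|)^{-1}$ in two cases. The first is when $|\lambda|$ is large and $|\arg\lambda|\geq0.005$. Here the claim follows by perturbation from the explicit Green function of $-\partial_x^2$ on the contour.

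The second is when $\lambda$ lies in a compact subset of $\mathbb C\setminus[1,\infty)$. The Green function of $-\partial_y^2+V_0+4H'\otimes H'-\lambda$ on the line is built from $H'$ and the Jost solutions. So it continues analytically to doubly infinite contours, and decays exponentially off the diagonal. We glue it to the Dirichlet Green function of $-\partial_x^2+1-\lambda$, using cutoffs that vary between $\frac14\Re\ell$ and $\frac34\Re\ell$. The result inverts $\tilde L-\lambda$ on both sides up to $o(1)$.

Now $K=\frac1{2\pi i}\int e^{-\omega z}(\tilde L-\omega^2)^{-1}d\omega$. We integrate around the union of a thin neighborhood of $[1,A]$ and the set $\{|\omega|\geq A,\ |\arg\omega|\le0.003\}$, with $A$ large. On this curve $\Re(\omega z)\geq\mu\Re z$.
\end{proof}

\begin{lemma}\label{compare}
Let $0<\mu_0<\mu<1$. Consider a path on which $\rho$ is large, a point $\sigma_0$ inside it, and a fixed contour. Let $\cW(\Re\sigma)>0$ be such that $\ln\cW$ increases away from $\sigma_0$ with slope in $[\mu_0,\mu]$. Suppose that $\cL w=Bw+g$ on the path, with $\norm B\lesssim\rho^{-1}$ and $\norm g\le\cW$. Suppose also that $\norm w\le\cW$ within distance $2$ of the ends, and that $a=\ip wY$ satisfies $|a|+|a'|\le\cW$ at $\sigma_0$. Then $\norm w\lesssim\cW$ on the path.
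\end{lemma}
\begin{proof}
We cut $w$ off near the ends, which changes $g$ by $O(\cW)$. Let $X=\sup\norm w/\cW$ and $X_1=1+X/\min\rho$. Local elliptic regularity gives $\norm{w_\sigma}\lesssim(1+X)\cW$. Hence
\[
a''=\ip{\cL w}Y+\ip w{LY+Y_{\sigma\sigma}}+2\ip{w_\sigma}{Y_\sigma}=O(X_1\cW).
\]
Two integrations from $\sigma_0$ give $|a|\lesssim X_1\cW$. So $(\tilde L-\partial_\sigma^2)w=aY-\cL w=O(X_1\cW)$. We insert this in
\[
w(\sigma)=\int K(\sigma;\pm(\sigma-\sigma'))\,(\tilde L(\sigma)-\partial_{\sigma'}^2)w(\sigma')\,d\sigma',
\]
where the sign makes the real part positive. Since $\|\tilde L(\sigma)-\tilde L(\sigma')\|\lesssim|\sigma-\sigma'|/\rho$, Lemma \ref{kernel} with an exponent in $(\mu,1)$ gives $X\lesssim X_1$. Therefore $X\lesssim1$.
\end{proof}

We will often use the following consequence, obtained with slope $\frac12$ near the ends and a small slope elsewhere. Let the path have length $O(\Sigma)$, let $g=0$, $w=O(1)$, and $|a|+|a'|\le e^{-c\Sigma}$ at a point at distance $c\Sigma$ from the ends. Then $\norm w\lesssim e^{-c'\Sigma}$ at all points at distance $c\Sigma$ from the ends.

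Next, let $L_\ell=-\partial_x^2+V_0(x-\ell)$ on the real half-line.

\begin{lemma}\label{cavity}
Fix $N$, and let $\Re\ell$ be large and $|\Im\ell|\le1.2$. In the strip $\frac18\le\Re\omega\le\omega_{N+7/4}(\Re\ell)$, the poles of $(L_\ell-\omega^2)^{-1}$ are simple and equal to
\[
\tilde\omega_m=\omega_m(\ell)+O(e^{-7\Re\ell/4}),\qquad1\le m\le N+1 .
\]
At distance $c|\ell|^{-2}$ from them, $\norm{(L_\ell-\omega^2)^{-1}}\lesssim|\ell|^3|\omega|^{-2}$. For real $\ell$, these facts are uniform in $N$ as long as $\omega_{N+2}(\ell)$ stays below a fixed number smaller than $2$. For fixed $m$, the eigenfunction $\psi_m$ with $\ip{\psi_m}{\psi_m}=1$ is holomorphic in $\ell$ and bounded in norm.
\end{lemma}
\begin{proof}
Write $\omega^2=1+q^2$ with $\Im q\geq0$. If $q$ is not small, we argue as in Lemma \ref{kernel}, without the term of rank one.

For small $q$, the Green function is $f_D(x_<)f(q,x_>-\ell)/f(q,-\ell)$, where $f_D$ is the solution with $f_D(0)=0$, $f_D'(0)=1$. Formula \eqref{jost} and Rouch\'e's theorem locate the zeros of the denominator. At the stated distance from them, $|f(q,-\ell)|\gtrsim e^{\Im q\Re\ell}$. The Volterra equation gives $|f_D(x)|\lesssim|\ell|e^{x\Im q}$ for $x\le\Re\ell$, with growth at rate $\Re\kappa$ afterwards. So the Green function is $O(|\ell|^2)$, and it decays exponentially off the diagonal outside the cavity. Schur's test gives the bound.

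For real $\ell$ we use \eqref{jost} and the spectral theorem instead. Finally, $\psi_m=\pm\sqrt{2/\ell}\,(1+O(1/\ell))\,qf(q,x-\ell)$ with $q^2=\tilde\omega_m^2-1$.
\end{proof}

We now let $\ell$ vary slowly. Put $\varrho=\max(|\sigma|,R_1)$ and $\ell_*=\ln(2\sqrt2\max(\sigma,R_1))$. We consider $P=-\Delta+V$ for $\sigma\in\mathbb R$ and $x>0$, where for some function $\hat\ell(\sigma)$
\begin{equation}\label{class}
|\hat\ell-\ell_*|\lesssim1,\quad|\Im\hat\ell|\le1,\quad|\hat\ell^{(i)}|\lesssim\varrho^{-i}\ \ (1\le i\le3),\quad\|V-V_0(\cdot-\hat\ell)\|\lesssim\varrho^{-7/4}.
\end{equation}
We define $\cS_m(\sigma)=\int_{R_1}^\sigma\tilde\omega_m(\hat\ell)$, and the weights $\cW_0=e^{-\sigma/2}$ and $\cW_m=\exp(-\int_{R_1}^\sigma\omega_{m+1/2}(\ell_*))$. As $\sigma\to+\infty$,
\begin{equation}\label{Lambda}
\Re\cS_m(\sigma)=\sigma+(m^2+o(1))\Lambda(\sigma),\qquad\Lambda(\sigma)=\frac{\pi^2\sigma}{2\ln^2\sigma}.
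\end{equation}
Let $X_m$ be the space with norm $\sup_\sigma\varrho^{3/2}|e^{\cS_m}|\norm{f(\sigma)}$.

\begin{lemma}\label{modes}
Fix $N$ and let $R_1$ be large. Let $f$ be bounded, with compact support in $\sigma$. For $0\le m\le N$, the equation $Pu=f$ has a unique solution $G_mf=O(\cW_m)$. For $1\le m\le N$,
\begin{equation}\label{jump}
G_{m-1}f=G_mf+\Theta_m(f)\Psi_m,\qquad|\Theta_m(f)|\lesssim\norm f_{X_m},\qquad\norm{G_Nf}\lesssim\norm f_{X_{N+1}}|e^{-\cS_{N+1}}|.
\end{equation}
Here $P\Psi_m=0$, and for a number $c_m$ with $|c_m-1|\le\frac12$,
\[
\sqrt{2\tilde\omega_m}\,e^{\cS_m}\Psi_m=\begin{cases}\psi_m+O(\varrho^{-1/2}),&\sigma<0,\\ c_m\psi_m+O(\varrho^{-1/2}),&\sigma>0.\end{cases}
\]
The numbers $\Theta_m(f)$ and $c_m$ are continuous under locally uniform convergence of $V$, $\hat\ell$ and the derivatives of $\hat\ell$, within the class \eqref{class}. Finally, if $Pu=0$ on $|\sigma'-\sigma|\le\sqrt\varrho$, then
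\begin{equation}\label{local}
\frac{\norm{u(\sigma)}}{\cW_m(\sigma)}\le\frac12\sup_{|\sigma'-\sigma|\le\sqrt\varrho}\frac{\norm{u(\sigma')}}{\cW_m(\sigma')}.
\end{equation}
If $\hat\ell=\ell_*$ for large $\sigma$, then \eqref{local} holds for large $\sigma$ uniformly in $m$, as long as $\omega_{m+2}(\ell_*)$ stays below a fixed number smaller than $2$.
\end{lemma}
\begin{proof}
See the Appendix.
\end{proof}

\subsection{Solutions in complex time}
Let $R$ be a large constant. We use two kinds of convex polygons. Each comes with a scale $\Sigma\gg R$, a marked point, a contour, and a number $\varepsilon\le1$ such that $|h|\lesssim\varepsilon/\rho$. On each of them $\rho$ is comparable to $\min(|\sigma|,\Sigma)$, and the sides have slope at most $100$.

\emph{Parallelograms.} Let $b>0$, $\Sigma=1/b$, $\tau_m=1+m/100$ and $\varepsilon=e^{-\tau_m}$. In the variable $b\sigma$, the polygon $\mathcal P_m$ has vertices
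\[
-0.01+i\tau_m,\qquad\tfrac\pi2+i\tau_m,\qquad\pi+0.01+i(\tau_m+100),\qquad\tfrac\pi2+i(\tau_m+100).
\]
Its marked point is $\frac\pi2+i(\tau_m+50)$. For $m=0$, we take the convex hull of these vertices together with $bR$ and $\frac\pi2-0.01i$.

Since $\arg\sin(\xi+i\tau)=\frac\pi2-\arctan(\tan\xi\coth\tau)$ for $|\xi|<\frac\pi2$ and $\tau>0$, we have $|\Im\ell|\le\frac\pi2+0.014$ on $\mathcal P_m$. Moreover $\Im\ell\le1.4$ if $\Im b\sigma\geq\tau_m+15$, and $\Im\ell\geq-1.4$ if $\Im b\sigma\le\tau_m+85$. Our contour has height $0.02$ for $y\geq100$, until $y$ reaches the value of $\ell$ at $bt=\tau_m+20$. It has height $-0.02$ beyond the value of $\ell$ at $bt=\tau_m+80$. It lies in $\Omega_\sigma$ for every $\sigma\in\mathcal P_m$.

\emph{Triangles.} Let $E$ be complex with $|E|\le4\Sigma^{-2}$, let $\varepsilon=1$, and fix a very small $\epsilon_1>0$. The triangle $\mathcal T^+(\Sigma)$ has vertices $\epsilon_1\Sigma e^{i(\pi-1/4)}$, $R$ and $(1-i\epsilon_1^2)\Sigma$. Its marked point is $\Sigma/2$. The contour has height $1.45$ for $2000\le y\le\ln(\sqrt{\epsilon_1}\Sigma)$, and height $0$ for $y\geq\ln(\Sigma/100)$. It lies in every $\Omega_\sigma$, because the product formula gives $|\arg(\sin z/z)|\le0.18|z|^2$ for $|z|\le2.01$. The triangle $\mathcal T^-(\Sigma)$ and its contour are the complex conjugates.

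We write $|a|_\sigma=|a(\sigma)|+\rho|a'(\sigma)|$. The \emph{slow data} of $\Phi+\eta$ at a point are the values of $\ip\eta Y$ and $\partial_\sigma\ip\eta Y$ there.

\begin{lemma}\label{exist}
Let $a_*$ solve \eqref{slow} on one of these polygons, with $|a_*|_\sigma\le\varepsilon\Sigma^{-7/4}$ at the marked point. There is a solution $\Phi+\eta$ of \eqref{ell}, holomorphic in $\sigma$, whose slow data at the marked point are $(a_*,a_*')$, and such that
\begin{equation}\label{eta}
\norm\eta\lesssim\varepsilon\rho^{-7/4},\qquad\norm{\eta-a_*Y}\lesssim\varepsilon\rho^{-1.9}.
\end{equation}
On the triangles it is holomorphic in $E$ and in the data. At distance $20$ from the boundary, $\eta$ extends holomorphically to $x\in\Omega_\sigma$, and the first bound holds on every contour, with any number of derivatives. At distance $c\rho$ from the boundary, $\|\eta^\perp\|\lesssim\varepsilon\rho^{-7/2}$.
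\end{lemma}
\begin{proof}
\textbf{Step 1.} (Approximate inverse.) For $\theta\in\{\frac74,1.9\}$ and $f$ holomorphic in $\sigma$, let
\[
[f]_\theta=\sup_\sigma\rho^\theta\big(\rho^2|\ip fY|+\rho^{3/2}\norm f\big).
\]
We define $\mathcal Gf(\sigma)=\int K(\sigma';\pm(\sigma-\sigma'))f^\perp(\sigma')\,d\sigma'$. The integral runs along the two segments from the leftmost vertex to $\sigma$, and from $\sigma$ to the rightmost vertex. This function is holomorphic and $O(\rho^{-3/2-\theta}[f]_\theta)$. It satisfies
\[
(\tilde L-\partial_\sigma^2)\mathcal Gf=f^\perp+\int(\tilde L(\sigma)-\tilde L(\sigma'))K(\sigma';\pm(\sigma-\sigma'))f^\perp(\sigma')\,d\sigma'.
\]
The integral is $O(\rho^{-5/2-\theta}[f]_\theta)$. So is $\ip{\mathcal Gf}Y$, because $K$ is symmetric and $\tilde LY=Y+O(\rho^{-2})$.

Let $a''-2h^2a=\ip fY$, with Cauchy data chosen so that $Tf=aY-\mathcal Gf$ has zero slow data at the marked point. On the segment from $\sigma$ to that point, $\rho(\sigma')\gtrsim\rho(\sigma)+|\sigma-\sigma'|$. By \eqref{slow}, the propagator from $|\cdot|_{\sigma'}$ to $|\cdot|_\sigma$ is $O(\rho(\sigma')/\rho(\sigma))$. Since $\theta>1$, we get $|a|_\sigma\lesssim\rho^{-\theta}[f]_\theta$.

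By Lemma \ref{approx} and $\ip{Y_\sigma}Y=0$, the function $\cL(aY)-(a''-2h^2a)Y$ is $O(\rho^{-2}|a|_\sigma)$, and its pairing with $Y$ is $O(\rho^{-3}|a|_\sigma)$. Altogether,
\[
[f-\cL Tf]_{\theta+1/2}\lesssim[f]_\theta,\qquad[\cL(a_*Y)]_{9/4}\lesssim\varepsilon .
\]

\textbf{Step 2.} (Contraction.) Let $\mathcal N(\eta)=F(\Phi+\eta)-F(\Phi)-F'(\Phi)\eta$. For $\eta=a_*Y+Tf$, equation \eqref{ell} becomes
\[
f=(f-\cL Tf)-\cL(a_*Y)-\mathcal R+\mathcal N(\eta).
\]
On the ball $[f]_{7/4}\le\varepsilon$, we have $\norm\eta\lesssim\varepsilon\rho^{-7/4}$ and $\|\eta^\perp\|\lesssim\varepsilon\rho^{-13/4}$. The last estimate of Lemma \ref{approx} gives $[\mathcal N(\eta)]_2\lesssim\varepsilon$, with the corresponding Lipschitz bound. Also $[\mathcal R]_{1.9}\lesssim\varepsilon$. For large $R$, the right side is therefore a contraction of the ball, and its fixed point has $[f]_{1.9}\lesssim\varepsilon$. This proves \eqref{eta} and the holomorphic dependence.

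\textbf{Step 3.} (Extension in $x$.) Let $x_0$ lie on the contour, and let $g=F(\Phi+\eta)-F(\Phi)-\mathcal R$. Along the contour, d'Alembert's formula gives
\begin{multline}\label{dal}
2\eta(\sigma,x)=\sum_\pm\eta(\sigma\pm i(x-x_0),x_0)+\int_{x_0-x}^{x-x_0}\eta_x(\sigma+i\tau,x_0)\,d\tau\\
+\int_{x_0}^x\int_{x'-x}^{x-x'}g(\sigma+i\tau,x')\,d\tau\,dx'.
\end{multline}
This is a Volterra equation with small data. Picard iteration solves it, holomorphically in $x$, on a thin convex neighborhood of the vertical section of $\Omega_\sigma$ through $x_0$. By uniqueness, the solution extends $\eta$. It is bounded by the local size of $(\eta,\eta_x)(\cdot,x_0)$ and of $\mathcal R$, which gives the bounds on other contours.

The last assertion follows from $\tilde L\eta^\perp=\eta_{\sigma\sigma}+\mathcal R-\mathcal N(\eta)-\ip\eta YLY$ and Cauchy's estimates.
\end{proof}

\begin{remark}\label{spread}
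Lemma \ref{compare} applies to the difference of two such solutions. We may replace $\sigma_0$ by a nearby point of the path, and then move the rest of the path by a bounded amount. So the resulting bound holds on discs of fixed radius. By \eqref{dal}, it then holds on every contour, with derivatives.
\end{remark}

\begin{lemma}\label{model}
Let $\Sigma_k=1.01^k\Sigma_0$, with $\Sigma_0$ large. There are solutions $\phi_k^\pm(\sigma,x;E)$ on $\mathcal T^\pm(\Sigma_k)$ as in Lemma \ref{exist}, holomorphic for $|E|<4\Sigma_k^{-2}$ and exchanged by complex conjugation, with the following properties. For $w_k=(\phi_k^+-\phi_k^-)/2i$ and real $x$,
\begin{align}
\norm{w_k(\sigma)}&\lesssim e^{-0.9\sigma}&&\text{for }2R\le\sigma\le\Sigma_k/2,\label{wk}\\
\norm{\phi^\pm_{k+1}-\phi_k^\pm}&\lesssim e^{-c\Sigma_k}&&\text{for }2R\le\sigma\le0.95\Sigma_k.\label{cauchy}
\end{align}
\end{lemma}
\begin{proof}
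We use the same function $a_*=\alpha_ka_1+\beta_ka_2$ for both signs. Lemma \ref{compare} on $[2R,0.99\Sigma_k]$, with slopes $0.9$ and $0.95$, gives \eqref{wk}. It also shows that $w_k$ is exponentially small near $\Sigma_{k+1}/2$.

Let $\mathbf p_k=(\alpha_k,\beta_k)$, with norm $|\alpha_k|/\Sigma_k+|\beta_k|\Sigma_k^2$. Express the mean of the slow data of $\phi_k^\pm$ at $\Sigma_{k+1}/2$ in the basis $a_1,a_2$, and call the result $\mathbf p_k+\mathbf d_k(E,\mathbf p_k)$. By \eqref{eta}, $\mathbf d_k=O(\Sigma_k^{-1.9})$ on a ball of radius $c\Sigma_k^{-7/4}$. So its Lipschitz constant on half of that ball is $O(\Sigma_k^{-0.15})$.

We want $\mathbf p_{k+1}=\mathbf p_k+\mathbf d_k$. Let $\mathsf T$ take the Taylor polynomial at $E=0$, of degree $0$ in the first component and of degree $1$ in the second. We solve
\[
\mathbf p_k=\sum_{i<k}(1-\mathsf T)\,\mathbf d_i(E,\mathbf p_i(E))-\sum_{i\geq k}\mathsf T\,\mathbf d_i(E,\mathbf p_i(E)).
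\]
If $\mathbf d_i=O(\Sigma_i^{-\theta})$ on its disc, Cauchy's estimates bound the $i$-th term on the $k$-th disc. The bound is $\Sigma_i^{-\theta}(\Sigma_i/\Sigma_k)^2$ for $i<k$, and $\Sigma_i^{-\theta}\Sigma_i/\Sigma_k$ for $i\geq k$. For $1<\theta<2$, the sum is $O(\Sigma_k^{-\theta})$. Hence the equation is a contraction on sequences of holomorphic functions of size $c\Sigma_k^{-7/4}$. Its solution is real for real $E$.

The slow data of $\phi_k^\pm$ and $\phi^\pm_{k+1}$ at $\Sigma_{k+1}/2$ now differ by $O(e^{-c\Sigma_k})$. We obtain \eqref{cauchy} from Lemma \ref{compare}, on a path that goes from $\Re\sigma=-c\Sigma_k$ to $2R$ and then to $0.99\Sigma_k$.
\end{proof}

By \eqref{cauchy} and Vitali's theorem, $\phi_k^\pm(\cdot;0)$ converges to a solution $\phi^\pm$. The solution $\phi^+$ is defined for large $|\sigma|$ with $-\epsilon_1^2/2\le\arg\sigma\le\pi-0.3$. It satisfies $\eta=O(|\sigma|^{-7/4})$ and $\eta^\perp=O(|\sigma|^{-7/2})$ there. The lower bounds in our theorems come from the next result, which is proved in Section \ref{secnodal}.

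\begin{theorem}\label{nonzero}
Let $w_\infty=(\phi^+-\phi^-)/2i$. There is $N$ such that $\norm{w_\infty(\sigma)}/\cW_N(\sigma)$ is unbounded as $\sigma\to+\infty$.
\end{theorem}

\section{Energy Estimate Method}\label{secenergy}
In this section $t$ and $x$ are real, $T=2v^{-3}$, and $\beta=\dot\ell=v\tanh bt$. In the next lemma we replace $\ell(t)$ by $\ell(0)$ for $t<0$, so that $\beta\geq0$. The functional in its proof is a half-line version of the corrected energies of \cite{JKL,M3}. For a function $w$, we set $Dw=w_t+\beta w_x$ and
\[
\alpha=\ip wY,\qquad\varpi=\ip{w_t}Y-\ip w{Y_t},\qquad\mathsf m=\|w^\perp\|+\norm{Dw}_{L^2},\qquad\mathsf a=\sup_t\frac{|\alpha(t)|}{t+1/v}.
\]

\begin{lemma}\label{energy}
Let $V=F'(\Phi+\eta)$, where $\eta$ is complex valued, $\norm\eta\lesssim v^{7/4}e^{-bt}$ and $\|\eta^\perp\|\lesssim v^2e^{-bt}$. Let $w_{tt}-w_{xx}+Vw=f$ on $[s,s']\subset[-1,T]$. Then
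\begin{align}
\sup\mathsf m&\lesssim\mathsf m(s)+\int\norm f_{L^2}dt+v^{-1/4}\mathsf a,\label{e1}\\
\mathsf a&\lesssim v|\alpha(s)|+|\varpi(s)|+\int\norm f_{L^2}dt+v^{3/4}\sup\mathsf m.\label{e2}
\end{align}
The propagator on $H^1\times L^2$ is $O(v^{-C})$ in both time directions.
\end{lemma}
\begin{proof}
Let $V_1=V_0(\gamma(x-\ell))$ and $Q=\frac12\int_0^\infty|Dw|^2+(1-\beta^2)|w_x|^2+V_1|w|^2\,dx$. The operator $-(1-v^2)\partial_x^2+V_1$ on the line is nonnegative, and coercive modulo $H'(\gamma(x-\ell))$. Extending $w$ by zero, we see that $Q$ is comparable to $\mathsf m^2$, up to an error $O(v^2e^{-2bt}|\alpha|^2)=O(\mathsf a^2)$. Since $DV_1=0$,
\[
\dot Q=-\frac\beta2|w_x(t,0)|^2+\dot\beta\Re\int w_t\bar w_x\,dx+\Re\int(f+(V_1-V)w)\overline{Dw}\,dx .
\]
The first term is nonpositive. We have $|\dot\beta|\lesssim v^2e^{-bt}$, $|V-V_1|\lesssim v^{7/4}e^{-bt}$ and $\norm{w_t}_{L^2}\lesssim\mathsf m+v|\alpha|$. Integration gives \eqref{e1}.

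Next, $\dot\alpha=\varpi+O(v\mathsf m)$. By Lemma \ref{approx},
\[
\dot\varpi=\ip fY+\ip w{\cL Y-(V-F'(\Phi))Y}=\ip fY+O(v^2e^{-bt}|\alpha|+v^{7/4}e^{-bt}\mathsf m).
\]
Since $\int v^2e^{-bt}(t+1/v)\,dt\lesssim1$, Gronwall's lemma gives \eqref{e2}.

These two estimates bound the forward propagator. For two homogeneous solutions, $\ip{w_t}z-\ip w{z_t}$ is constant. Taking $z(s)=0$ and $z_t(s)=\bar w(s)$, we bound $\norm{w(s)}_{L^2}$ by $v^{-C}$ times the norm of the data at any later time. The usual energy estimate, with $Vw$ as a source, then bounds the backward propagator.
\end{proof}

\begin{theorem}\label{link}
On $[-1,T]$, the traveling kink-kink differs by a negligible amount in $H^1\times L^2$ from a piecewise smooth function $\Phi+\eta$, with $\eta$ as in Lemma \ref{energy} and $\norm{\eta_t}\lesssim v^{11/4}e^{-bt}$. For $bt\le51$, this function is a solution $\phi_0$ on $\mathcal P_0$ given by Lemma \ref{exist}.
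\end{theorem}
\begin{proof}
Choose $M=O(v^{-2})$ with $\tau_M\geq bT$. Let $\phi_M$ be the solution on $\mathcal P_M$ with $a_*=0$. For $m<M$, let $\phi_m$ be the solution on $\mathcal P_m$ that has the slow data of $\phi_{m+1}$ at the marked point of $\mathcal P_m$.

By \eqref{eta}, the $i$-th step changes the data of $a_*$ by $O(e^{-\tau_i}v^{1.9})$. In real time, solutions of \eqref{slow} grow at most linearly in $bt$. So the data at step $m$ are bounded by $\sum_{i\geq m}(1+i-m)e^{-\tau_i}v^{1.9}\ll e^{-\tau_m}v^{7/4}$, and the construction continues down to $m=0$.

The long diagonal of the $m$-th parallelogram stays inside $\mathcal P_{m+1}$ for $|\Re b\sigma-\frac\pi2|\le\frac\pi2+0.005$. We apply Lemma \ref{compare} with $\mu=0.999$, and Remark \ref{spread}. At the marked point, $\phi_m-\phi_{m+1}$ and its time derivative are $O(e^{-1.574/v})$ for real $x$. This is negligible.

We now use $\phi_0$ for $bt\le51$, and $\phi_m$ for $\tau_{m-1}+50\le bt\le\tau_m+50$. The resulting function solves the equation, apart from $O(v^{-2})$ negligible jumps. At $t=T$, it is within $e^{-c/v^2}$ of $\phi$, by \eqref{pure} and \eqref{eta}. The backward bound of Lemma \ref{energy}, with a bootstrap for the quadratic terms, finishes the proof.
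\end{proof}

\section{Proof of Theorem \ref{nonzero}}\label{secnodal}
Here $E=0$, $\ell=\ln(2\sqrt2\sigma)$ and $y=x-\ell$. We write $w=w_\infty$ and $\varphi=(\phi^++\phi^-)/2$. Both functions are real for real $(\sigma,x)$ and holomorphic in a thin sector around the positive $\sigma$-axis. They satisfy
\[
\Delta w=Vw,\qquad V=\int_0^1F'(\phi^-+s(\phi^+-\phi^-))\,ds=V_0(y)+O(|\sigma|^{-7/4}).
\]
We assume that $w=O(\cW_m)$ for every $m$. We will show that $w$ has finitely many nodal lines, and then that it has arbitrarily many.

\medskip\noindent\textbf{Step 1.} (Faster decay.) Let $\epsilon>0$ and let $s$ be large. Choose $m$ such that $\omega_{m+1/2}(\ell)$ lies in $[2-2\epsilon,2-\epsilon]$ on $[s/2,2s]$. By \eqref{local}, the supremum of $\norm w/\cW_m$ on $[s,\infty)$ is at most its supremum on $[s-\sqrt s,s]$. Hence
\[
\sup_{\sigma\geq2s}\norm w\le e^{-(2-2\epsilon)s}\sup_{\sigma\geq s-\sqrt s}\norm w .
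\]
Iteration gives $\norm{w(s)}\le e^{-2s+o(s)}$.

As a function of $t$, $w(s+it)$ solves $w_{tt}+L_{\ell(s)}w=Bw$, with $|B|\lesssim|t|/s+s^{-7/4}$. The operator $L_{\ell(s)}$ is self-adjoint and nonnegative. So the energy built on $L_{\ell(s)}+\sup|B|$ grows at a rate $O(\sup|B|^{1/2})$. Consequently, also for the derivatives of $w$,
\begin{equation}\label{growth}
\norm{w(s+it)}\le\exp\big(-2s+o(s)+C|t|^{3/2}s^{-1/2}\big),\qquad|t|\le cs .
\end{equation}

\medskip\noindent\textbf{Step 2.} (The tail of $\phi^+$.) Let $0\le\arg\sigma\le2\pi/3$. By \eqref{residual},
\[
\mathcal R=-\sigma^{-4}\ln\sigma\,(H''+\tfrac32H')(y)+\sigma^{-4}\mathcal R_2(y)+O(|\sigma|^{-9/2}),
\]
with $\mathcal R_2$ real. We pair the equation of $\eta$ with $Y\approx2H'$. Then $a=2\ip\eta Y$ satisfies
\[
a''-2\sigma^{-2}a=\sigma^{-4}(\tfrac32\ln\sigma+c_1)+O(|\sigma|^{-9/2}).
\]
The bound $a=O(|\sigma|^{-7/4})$ excludes the homogeneous solutions. So $a=\sigma^{-2}(\frac38\ln\sigma+c_2)+O(|\sigma|^{-5/2})$, with $c_2$ real. The factor $\nu=1-\frac14\sigma^{-2}+\cdots$ contributes $-\frac14\sigma^{-2}\ln\sigma\,H'$ to $\Phi$. Thus, for real $y\geq0$ and with derivatives,
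\begin{equation}\label{expand}
\phi^+=H(y)+\frac{\ln\sigma}{8\sigma^2}H'(y)+\frac{H_2(y)}{\sigma^2}+O(|\sigma|^{-5/2}),
\end{equation}
where $H_2$ is real and $O((1+y)e^{-2y})$.

We also claim that
\begin{equation}\label{agmon}
|1-\phi^+|\lesssim e^{-7\Re y/4}\qquad\text{for large }\Re y .
\end{equation}
Take the path through $\sigma$ made of a ray in the direction $e^{i(\pi-1/3)}$ and a horizontal ray to the right, and fix $\Im x$. For large $\Re y$, we have $\Delta(1-\phi^+)=(4+o(1))(1-\phi^+)$. On a piece of the path with direction $e^{i\theta}$, the quadratic form of $4-\Delta$ conjugated by $e^{\lambda x}$ has real part at least
\[
\iint\cos\theta\,\big(|\nabla u|^2+(4-\lambda^2)|u|^2\big)-2\lambda|\sin\theta||u||u_x| .
\]
This is coercive if $\lambda<2\cos\theta$, and so for $\lambda\le1.8$ and $|\theta|\le\frac13$. We apply Agmon's argument, with a cutoff to large $\Re y$ and the weights $\exp(1.8\min(\Re y,A)-\epsilon|\sigma'-\sigma|)$, and let $A\to\infty$. Local regularity then gives \eqref{agmon}.

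\medskip\noindent\textbf{Step 3.} (The far field is not zero.) Let $\chi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\zeta=\chi(y)(1-\phi^+)$ and $f=(\Delta-4)\zeta$. In the variables $(\sigma,y)$, we have $\Delta=(\partial_\sigma-\sigma^{-1}\partial_y)^2+\partial_y^2$. For $y\geq2$, $f$ is a polynomial in $\zeta$ vanishing to second order.

For $0<p<2$ and $\kappa=\sqrt{4-p^2}$, we define
\[
I(\sigma)=\int e^{p\sigma+\kappa(\ell+y)}f\,dy,\qquad g(p)=\Im\int_\Gamma I\,d\sigma+\int_{R_2}^\infty\Im I\,d\sigma .
\]
Here $R_2$ is large, and $\Gamma$ goes from $\infty e^{2\pi i/3}$ to $R_2$ along a ray and an arc. For real $\sigma$ and $y\geq2$, we have
\[
|\Im f|\lesssim e^{-7y/4}|w|,\qquad|w|\lesssim\min(e^{-7y/4},e^{-(2-\epsilon)\sigma}).
\]
The last integral therefore converges for $\kappa<\frac74$. For $\kappa\geq1.7$ it converges as well, because $p\le1.1$ and $|w|\lesssim e^{-7y/16-1.4\sigma}$. So $g$ is analytic on $(0,2)$, and the last integral stays bounded as $p\to0$.

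Interpolating between \eqref{expand} and \eqref{agmon}, we get
\[
f=f_0(y)+\sigma^{-2}\ln\sigma\,f_1(y)+\sigma^{-2}f_2(y)+O(|\sigma|^{-25/12}e^{-49y/24}).
\]
The functions $f_i$ are real and $O(e^{-3y})$, with $f_0=(\partial_y^2-4)(\chi(1-H))$ and $f_1=-\frac18(\partial_y^2-4)(\chi H')$. Integration by parts gives $\int e^{2y}f_0=-2$ and $\int e^{2y}f_1=\frac12$. We use Hankel's formula
\[
\Im\int_\Gamma e^{p\sigma}\sigma^sd\sigma=\sin(\pi s)\,\Gamma(s+1)\,p^{-s-1}
\]
and its derivative in $s$, together with $\kappa=2-p^2/4+O(p^4)$. The terms with $f_2$ and with the remainder contribute $o(1/p)$. We find
\[
g(p)=8\Big(-2\cdot\frac{-\pi}{2p}+\frac12\cdot\frac\pi p\Big)+o\Big(\frac1p\Big)=\frac{12\pi+o(1)}p .
\]
Hence the zeros of $g$ are isolated.

Now let $\kappa<\frac74$. Then $I=J'$, where $J=\int e^{p\sigma+\kappa x}(\partial_\sigma\zeta-p\zeta)\,dx$ and $\partial_\sigma$ is taken at fixed $x$. It follows that, for $u=\chi(\sigma-R_2)\Im\zeta$ on the real plane,
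\[
g(p)=\lim_{\sigma\to+\infty}\Im J(\sigma)=\iint e^{p\sigma+\kappa x}(\Delta-4)u\,d\sigma\,dx .
\]
The integrand decays exponentially. We write $u$ as the convolution of $(\Delta-4)u$ with the fundamental solution, and use dominated convergence. Along the ray $(\sigma,x)=r(p,\kappa)/2$, we obtain
\begin{equation}\label{far}
w=\frac{g(p)+o(1)}{4\sqrt{\pi r}}\,e^{-2r}.
\end{equation}

\medskip\noindent\textbf{Step 4.} (Finitely many nodal lines.) For fixed $y_0$ and large $\sigma$, we have $\varphi_x>0$ on $y\le y_0$, because $\Phi_x\gtrsim1/\sigma$ there. On $y\geq y_0$, with $y_0$ large, $\Delta\varphi_x=\Re F'(\phi^+)\varphi_x+O(e^{-\sigma})$ and $3\le\Re F'(\phi^+)\le5$. The maximum principle gives $\varphi_x\geq ce^{-3y}-Ce^{-\sigma}$.

Hence we can choose $0<\alpha\le\frac14$ and $R_3$ such that $\varphi_x>0$ on
\[
\mathcal O=\{\sigma\geq R_3,\ |x|\le\alpha\sigma\},
\]
and, by \eqref{far}, $w\neq0$ on the two slanted sides of $\mathcal O$. Since $w$ is analytic, it has finitely many zeros on $\partial\mathcal O$.

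Conservation of momentum says that $\partial_\sigma J_1+\partial_xJ_2=0$, where
\[
J_1=\Im(\phi^+_\sigma\phi^+_x),\qquad J_2=\tfrac12\Im\big((\phi_x^+)^2-(\phi_\sigma^+)^2-U(\phi^+)\big).
\]
The function $\Xi=\int_\sigma^\infty J_2\,d\sigma'-\varphi_\sigma w$ tends to $0$ at infinity in $\mathcal O$. It satisfies
\begin{equation}\label{stream}
\Xi_x=\varphi_xw_\sigma-\varphi_{\sigma x}w,\qquad\text{and}\qquad\nabla\Xi=\varphi_x(-w_x,w_\sigma)\quad\text{on }\{w=0\}.
\end{equation}

The nodal set of $w$ is a locally finite graph. We orient its edges by $(-w_x,w_\sigma)$, so that $\Xi$ strictly increases along them. At a vertex, $w$ is to leading order a harmonic polynomial, so incoming and outgoing edges alternate. Pairing them splits the graph into oriented curves without common edges.

Take a point of such a curve where $\Xi\neq0$, and follow the curve in the direction in which $|\Xi|$ grows. The curve stays in a compact set and cannot repeat an edge. It must therefore reach $\partial\mathcal O$, and only finitely many edges do so. We conclude that there is $N_0$ such that
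\begin{equation}\label{valence}
|\Xi|\text{ takes each positive value at most }N_0\text{ times on }\{w=0\}\cap\mathcal O .
\end{equation}
Counting nodal lines from the boundary is a classical device for planar elliptic equations; see for instance \cite{Al}.

\medskip\noindent\textbf{Step 5.} (Too many nodal lines.) The function
\[
Z(\sigma)=e^{2\sigma}\Xi(\sigma,0)=e^{2\sigma}\int_\sigma^\infty\varphi_xw_x(\sigma',0)\,d\sigma'
\]
is holomorphic in a thin sector. The function $w(s+it,x)$ solves the wave equation $w_{xx}-w_{tt}=Vw$, with $x$ as time. Therefore
\[
|w(s,x)|\le e^{Cx}\sup_{|t|\le x}|w_x(s+it,0)|.
\]
We apply this at $x=\alpha_ks_k$. Here $\alpha_k\to0$ are slopes for which $g\neq0$ in \eqref{far}, and $s_k\to\infty$ fast enough. Since $\varphi_x(\sigma,0)\sim1/(\sqrt2\sigma)$, we find a point at distance $O(\alpha_ks_k)$ from $s_k$ where $\ln|Z|\geq-C\alpha_ks_k$. Put $r_k=\sqrt{\alpha_k}s_k$. By \eqref{growth}, $\ln|Z|\le o(r_k)$ on $|\sigma-s_k|\le20r_k$.

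By Jensen's formula, $Z$ has $o(r_k)$ zeros $z_i$ within distance $8r_k$ of the point just found. On $|\sigma-s_k|\le2r_k$ we have $Z'/Z=\sum(\sigma-z_i)^{-1}+o(1)$, by the Borel--Carath\'eodory theorem (Lemma $\alpha$ in \cite[\S3.9]{Ti}). For real $s\in[s_k-r_k,s_k+r_k]$ outside a set of measure $o(r_k)$, the following three estimates hold:
\begin{itemize}
\item $\ln|Z(s)|=o(r_k)$, by Cartan's lemma;
\item $\sum(s-z_i)^{-1}=o(1)$, by the weak $(1,1)$ inequality for the Hilbert transform;
\item $\sum|s-z_i|^{-2}=o(1)$, by Chebyshev's inequality away from the zeros.
\end{itemize}
At such points, $Z(s+z)/Z(s)\to1$ locally uniformly in $z\in\mathbb C$.

For bounded $x$ we have $V\to1$, $s\varphi_x\to\cosh x/\sqrt2$ and $s\varphi_{\sigma x}\to0$. The wave equation above and \eqref{stream} now give, locally in $C^1$,
\[
\frac{w(s+z,x)}{s\,\Xi(s,0)}\to\sqrt{\tfrac83}\,e^{-2z}\sin\sqrt3x,\qquad
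\frac{\Xi(s+z,x)}{\Xi(s,0)}\to e^{-2z}\Big(\cosh x\cos\sqrt3x-\frac{\sinh x\sin\sqrt3x}{\sqrt3}\Big).
\]
Fix an integer $A$. Over $[s,s+1]$ there are nodal arcs near $x=i\pi/\sqrt3$ for $i=1,\dots,A$. Along each of them, $\ln|\Xi|$ varies by more than $1$ and stays within $3r_k$ of $-2s_k$. We can choose at least $r_k/2$ disjoint intervals $[s,s+1]$ of this kind. Then \eqref{valence} gives $Ar_k/2\le6N_0r_k$. This is false for $A>12N_0$, and the proof is complete.\qed

\section{Proof of Theorem \ref{profile}}\label{secprofile}
\noindent\textbf{Step 1.} (Stokes constants.) We take $N$ from Theorem \ref{nonzero}, and then $R_1$ large. For large $k$ we define an operator $P_k$ in the class \eqref{class}. On $[R_1,0.95\Sigma_k]$ we put
\[
\hat\ell_k=\ell,\qquad V_k=\int_0^1F'(\phi_k^-+s(\phi_k^+-\phi_k^-))\,ds,
\]
so that $P_kw_k=0$ there. Elsewhere $V_k=V_0(\cdot-\hat\ell_k)$, where $\hat\ell_k=\ell_*$ outside $[R_1/2,\Sigma_k]$. We interpolate with cutoffs that do not depend on $E$, and the left cutoff does not depend on $k$.

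Let $\chi$ increase from $0$ to $1$ on $[R_1,R_1+1]$. We define
\[
f_k=-\chi''w_k-2\chi'\partial_\sigma w_k,\qquad\theta_m^k(E)=\Theta_m^k(f_k),\qquad 1\le m\le N .
\]
The functions $\theta_m^k$ are holomorphic and uniformly bounded for $|E|<4\Sigma_k^{-2}$.

By \eqref{jump}, the number $-\Theta_m(f)$ is the coefficient of $e^{-\cS_m}\psi_m/\sqrt{2\tilde\omega_m}$ in $G_mf$ as $\sigma\to-\infty$. We regard $G_m^kf_k$ as a solution for $P_{k+1}$ and use uniqueness. This gives
\[
\theta_m^k=\Theta_m^{k+1}\big(f_k+(V_{k+1}-V_k)G_m^kf_k\big),\qquad G_m^kf_k=\sum_{m<i\le N}\theta_i^k\Psi_i^k+G^k_Nf_k .
\]
By \eqref{cauchy}, $f_{k+1}-f_k$ and $V_{k+1}-V_k$ are $O(e^{-c\Sigma_k})$ outside $[0.95\Sigma_k,\Sigma_{k+1}]$. Put $\Lambda_k=\Lambda(0.95\Sigma_k)$ and $\theta^k_{N+1}=1$. From \eqref{Lambda} we obtain
\begin{equation}\label{triangular}
|\theta_m^{k+1}-\theta_m^k|\le\sum_{m<i\le N+1}|\theta_i^k|\,e^{-(i^2-m^2-o(1))\Lambda_k},\qquad|E|\le3.9\Sigma_k^{-2}.
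\end{equation}
In particular, the $l$-th Taylor coefficient of $\theta_m^k$ at $E=0$ converges to a number $\theta_{m,l}$.

In the limit $k\to\infty$ with $E=0$, we have $\chi w_\infty=G_0f_\infty$ by \eqref{wk}. If $\theta_{m,0}$ vanished for all $m\le N$, then \eqref{jump} would give $w_\infty=O(\cW_N)$, contradicting Theorem \ref{nonzero}. So we can define
\[
n=\min\{m:\theta_{m,l}\neq0\text{ for some }l\},\qquad j=\min\{l:\theta_{n,l}\neq0\}.
\]
Summing \eqref{triangular} with Cauchy's estimates, we find
\begin{equation}\label{lead}
\theta_n^k(E)=\theta_{n,j}E^j+O(|E|^{j+1}+e^{-\Lambda_k}),\qquad|E|\le3.5\Sigma_k^{-2}.
\end{equation}

\medskip\noindent\textbf{Step 2.} (The lower modes.) We claim that
\begin{equation}\label{flat}
|\theta_m^k(E)|\le e^{-(n^2-m^2-o(1))\Lambda_k}\qquad\text{for }m<n,\quad|E|\le3.5\Sigma_k^{-2}.
\end{equation}
We use a discrete form of the principle that a flat Gevrey function is exponentially small. Let $r_k=r\Sigma_k^{-2}$. Suppose that $g_k$ and $g_{k+1}$ are holomorphic on $|E|\le r_k$, that $|g_{k+1}-g_k|\lesssim e^{-A\Lambda_k}$ there, and that every Taylor coefficient of $g_k$ tends to $0$.

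We can sum the differences either from $k$ to infinity, or from the first index to $k$. So the $l$-th coefficient of $g_k$ is bounded by a constant times each of
\[
\sum_{i\geq k}e^{-A\Lambda_i}r_i^{-l},\qquad\sum_{i\le k}e^{-A\Lambda_i}r_i^{-l}.
\]
For $0<A'<A$, the sequence $e^{-A'\Lambda_i}r_i^{-l}$ is log-concave in $i$. On at least one side of $k$, it is therefore at most its value at $k$. Hence the coefficient is $O(e^{-A'\Lambda_k}r_k^{-l})$, uniformly in $l$. It follows that $|g_k|\lesssim e^{-A'\Lambda_k}$ on $|E|\le r'\Sigma_k^{-2}$, for any $r'<r$.

We apply this to $m=n-1,\dots,1$ in turn, using \eqref{triangular} and reducing $r$ slightly each time. This proves \eqref{flat}.

\medskip\noindent\textbf{Step 3.} (Matching.) By Theorem \ref{link}, for $|t|\le1$,
\[
\ip{\phi_t(t)}{Y(\sigma_*)}=-(\tfrac12+o(1))v^2t+O(v^{11/4}).
\]
So this quantity vanishes at some $t_0=O(v^{3/4})$. The function $\tilde\phi(\sigma)=\phi_0(\sigma+it_0)$ is again $\Phi+O(\rho^{-7/4})$. On the real axis, up to negligible errors,
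\begin{equation}\label{bc}
\Im\tilde\phi(\sigma_*)=0,\qquad\partial_\sigma\Im\tilde\phi(\sigma_*)=-\phi_t(t_0),\qquad\partial_\sigma\ip{\Im\tilde\phi}Y(\sigma_*)=0 .
\end{equation}
By interpolation, the first error is also negligible in $H^3$. The polygon $\mathcal P_0$ contains $[2R,(1+c)\sigma_*]$. So Lemma \ref{compare} gives $\Im\tilde\phi=O(e^{-c/v})$ on $[\sigma_*/4,\sigma_*]$.

Choose $k$ with $1.8\le b\Sigma_k\le1.82$. Let $s$ and $E$ be real, with $|s|\le v^{1/2}$ and $|E-b^2|\le v^{7/2}$. On a disc of radius $c/v$ around $\Sigma_k/2$,
\[
\ip{\tilde\phi(\sigma+s)-\phi_k^+(\sigma;E)}Y=-\tfrac12sa_1-\tfrac14(E-b^2)a_2+O(v^{7/4}).
\]
By Brouwer's theorem, the real parts of this function and of its derivative vanish at $\Sigma_k/2$ for some
\begin{equation}\label{sE}
s=O(v^{3/4}),\qquad E=v^2+O(v^{15/4}).
\end{equation}
The imaginary parts are $O(e^{-c/v})$, by the previous paragraph and \eqref{wk}.

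Let $\sigma^\dagger=\sigma_*-s$. We apply Lemma \ref{compare} on the path that starts at $\Re\sigma=-c/v$, runs parallel to the left side of $\mathcal P_0$ to $2R$, and continues to $(1+c)\sigma_*$. It gives
\begin{equation}\label{match}
\|\tilde\phi(\sigma+s)-\phi_k^+(\sigma;E)\|\lesssim e^{-c/v}\qquad\text{on }[2R,\sigma^\dagger],
\end{equation}
with $c$ independent of $R_1$.

\medskip\noindent\textbf{Step 4.} (Reflection at the real time axis.) Let $u=G_0^kf_k$. We have $1.05\sigma^\dagger\le0.92\Sigma_k$, so $\Lambda(\sigma)\le0.97\Lambda_k$ for $\sigma^\dagger-2\le\sigma\le1.05\sigma^\dagger$. On this interval, \eqref{jump}, \eqref{lead} and \eqref{flat} show that the $n$-th mode dominates both the lower and the higher modes:
\[
u=2^{-1/2}c_n^\infty\theta_{n,j}\,v^{2j}e^{-\cS_n}(\psi_n+o(1)).
\]
Here $c_n^\infty\neq0$ is the constant of Lemma \ref{modes} for the limiting potential. By \eqref{sE} and Lemma \ref{cavity}, $\cS_n(\sigma^\dagger)=S_n(v)+c_0+o(1)$ for a constant $c_0$. So, for a constant $K_1\neq0$,
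\begin{equation}\label{uas}
u(\sigma^\dagger)=\delta(v)(K_1\psi_n+o(1)),\qquad u_\sigma(\sigma^\dagger)=-\delta(v)(K_1\psi_n+o(1)).
\end{equation}

If we cut $\chi w_k$ off at $\Sigma_k/2$, we create a source of size $e^{-0.45\Sigma_k}$. The operator $G_0$ is bounded from $\varrho^{-3/2}e^{-\sigma/4}$ to $e^{-\sigma/4}$, see the Appendix. Hence $u-w_k=O(e^{-c/v})$ on $[R_1+1,R_1+5]$.

Let $\tilde w=\Im\tilde\phi(\cdot+s)$. By \eqref{match}, $\Delta\tilde w=\tilde V\tilde w$ with $\tilde V=V_k+O(e^{-c/v})$. On $[R_1+1,\sigma^\dagger]$, we define
\[
z(\sigma)=\tilde w(\sigma)-u(\sigma)+\chi_1(\sigma)\big(u(2\sigma^\dagger-\sigma)-\tilde w(\sigma^\dagger)\big),
\]
where $\chi_1$ increases from $0$ to $1$ on $[0.95\sigma^\dagger,0.96\sigma^\dagger]$. Then $z(\sigma^\dagger)=0$, and $z=O(e^{-c/v})$ near the left end. The function $\Phi(\cdot+s)$ is even about $\sigma^\dagger$. So $V_k(2\sigma^\dagger-\sigma)-\tilde V(\sigma)=o(1)$ on the support of $\chi_1$. Therefore
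\[
(\Delta-\tilde V)z=O(e^{-c/v-\sigma})+o(\delta(v)).
\]
Also $\partial_\sigma\ip zY(\sigma^\dagger)=o(\delta(v))$, by \eqref{bc} and $\ip{\psi_n}Y=o(1)$.

We extend $z$ oddly about $\sigma^\dagger$ and apply Lemma \ref{compare} with $\cW=\epsilon\delta(v)e^{\mu|\sigma-\sigma^\dagger|}$. Here $\epsilon>0$ is arbitrary, and $1-\mu$ is much smaller than $c$, which is allowed because $R_1$ is large. The hypotheses hold for small $v$, since $\delta(v)=e^{-(1+o(1))\sigma^\dagger}$. We get $z_\sigma(\sigma^\dagger)=o(\delta(v))$. By \eqref{bc} and \eqref{uas},
\begin{equation}\label{kick}
\phi_t(t_0)=2K_1\delta(v)\psi_n+o(\delta(v))\qquad\text{in }L^2 .
\end{equation}
In particular $K_1$ is real. Here $\ell=\ln(1/v)+O(1)$, and \eqref{jost} gives $\psi_n=\pm\sqrt{2/\ell}\,\sin(n\pi x/\ell)\mathbf 1_{x\le\ell}+o(1)$. Returning to the original variables proves Theorem \ref{profile}.\qed

\section{Proof of Theorem \ref{main}}\label{secmain}
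We reverse time and study $\phi^\flat(t)=\phi(2t_0-t)$ for $t\geq t_0$. A time $t'<0$ in Theorem \ref{main} corresponds to $t=\sqrt2|t'|+b^{-1}\ln\frac{\sqrt2}v+2t_0$. The window in \eqref{sharp} is mapped into $[5v^{-2},T]$.

\medskip\noindent\textbf{Step 1.} (Linear bounds.) Let $w=\phi^\flat-\phi$ and $\cA=-4K_1\delta(v)$. By \eqref{kick} and the choice of $t_0$,
\[
w(t_0)=0,\qquad w_t(t_0)=\cA\psi_n+o(\cA),\qquad\varpi(t_0)=O(v\cA).
\]
We apply Lemma \ref{energy} with the potential of Theorem \ref{link}. The source is $O(\norm w^2)$ plus a negligible multiple of $\norm w$. A bootstrap gives
\begin{equation}\label{lin}
\sup\mathsf m\lesssim|\cA|,\qquad\mathsf a\lesssim v^{3/4}|\cA|\qquad\text{on }[t_0,T].
\end{equation}

\medskip\noindent\textbf{Step 2.} (The mode in the expanding cavity.) Let $\psi=\psi_n(\ell(t),x)$, $\omega=\tilde\omega_n(\ell(t))$ and $\lambda=\beta/\ell$. We set
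\[
\xi=\Im(e^{i\theta}\psi),\qquad\theta=\int_{t_0}^t\omega-\frac{\lambda x^2}2 .
\]
Applying $\partial_t^2+L_\ell$ to $e^{i\theta}\psi$ gives $e^{i\theta}$ times
\[
(\omega^2-\theta_t^2+\theta_x^2)\psi+\psi_{tt}+i\theta_{tt}\psi+2i(\theta_t-1)\beta\psi_\ell+2i\lambda\big(\ell\psi_\ell+x\psi_x+\tfrac12\psi\big).
\]
Since $\dot\lambda=\dot\beta/\ell-\lambda^2$, the first factor is $O(\dot\beta\ell+v^2\ell^{-2}+v^4)$ for $x\lesssim\ell$. The operator in the last bracket annihilates $\ell^{-1/2}\sin(n\pi x/\ell)$. By \eqref{jost}, this bracket, $\psi_\ell$ and $\psi_{\ell\ell}$ are all $O(1/\ell)$ in $L^2$. Replacing $V_0(x-\ell)$ by $V$ costs $O(v^2/\ell+v^{7/4}e^{-bt})$. In total,
\[
\norm{\xi_{tt}-\xi_{xx}+V\xi}_{L^2}\lesssim v\ell^{-2}+v^2\ell^{-1}+v^4+v^{7/4}e^{-bt}.
\]
The integral of the right side over $[t_0,T]$ is $o(1)$.

We apply \eqref{e1} to $w-\cA\xi$. Its quantity $\mathsf a$ is $O(v^{3/4}\cA)$ by \eqref{lin}, so its quantity $\mathsf m$ is $o(\cA)$. Thus, in $H^1\times L^2$,
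\begin{equation}\label{wform}
(w,w_t)=\cA(\xi,\xi_t)+\tilde\alpha(t)(Y,-\beta Y_x)+o(\cA),\qquad|\tilde\alpha|\lesssim v^{3/4}(t+1/v)|\cA| .
\end{equation}

\medskip\noindent\textbf{Step 3.} (Modulation.) Let $t\geq4v^{-1}\ln(1/v)$. By Theorem \ref{link}, $\phi$ differs from the pair of kinks with speed $v$ and position $vt+\gamma^{-1}\ln\frac{\sqrt2}v$ by $O(e^{-bt})+o(\cA)$. To first order, the term with $\tilde\alpha$ in \eqref{wform} is a change of this position. The symplectic form is uniformly nondegenerate on the tangent planes of the family $\vec H_{v,y}$.

The implicit function theorem therefore gives a decomposition $(\phi^\flat,\phi^\flat_t)=\vec H_{v_f,y}+\vec r$ with $\vec r$ symplectically orthogonal to the family. Since $(\xi,\xi_t)$ is $o(1)$ near the kink,
\begin{equation}\label{rform}
\vec r=\cA(\xi,\xi_t)+o(\cA)+O(e^{-bt}),\qquad y=vt+\gamma^{-1}\ln\tfrac{\sqrt2}v+O(|\cA|t+e^{-bt}).
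\end{equation}

Let $\mathcal E_+$ and $\mathcal P_+=-\int_0^\infty\phi^\flat_t\phi^\flat_x\,dx$ be the energy and the momentum on $x>0$. Let
\[
Q_0=\frac12\int_0^\infty r_2^2+(\partial_xr_1)^2+F'(H_{v_f,y})r_1^2\,dx .
\]
Orthogonality to $\partial_v\vec H$ makes $Q_0$ comparable to $\norm{\vec r}_{H^1\times L^2}^2$. Orthogonality to $\partial_y\vec H$ removes the linear terms in the expansions of $\mathcal E_+$ and $\mathcal P_+$. With $\gamma_f=(1-v_f^2)^{-1/2}$, we obtain
\begin{equation}\label{EP}
\frac\gamma4=\mathcal E_+=\frac{\gamma_f}4+(1+o(1))Q_0+O(e^{-y}),\qquad\mathcal P_+=\frac{\gamma_fv_f}4+O(Q_0+e^{-y}).
\end{equation}
Together with \eqref{rform}, this proves \eqref{upper} for $t\le T$.

For $5v^{-2}\le t\le T$, we have $e^{-y}=o(\cA^2)$ and $Q_0=(\frac12+o(1))\cA^2$. Hence
\[
v-v_f=(2+o(1))\cA^2/v .
\]
This proves \eqref{sharp}, with $K=32K_1^2$.

\medskip\noindent\textbf{Step 4.} (Later times.) We use the monotonicity argument of Section 5 of \cite{M3}. Since $\dot{\mathcal P}_+=\frac12\phi^\flat_x(t,0)^2\geq0$, the quantity
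\[
\mathcal E_+-v\mathcal P_+=\tfrac14\gamma_f(1-vv_f)+(1+o(1))Q_0+O(e^{-y})
\]
does not increase. The first term on the right is always at least $1/(4\gamma)$. At $t=T$, it exceeds this value by $O((v-v_f)^2)=o(\cA^2)$.

As long as the decomposition exists and $y\geq y(T)$, we therefore have $Q_0\le(\frac12+o(1))\cA^2$. By \eqref{EP}, we then have $|v-v_f|\le(2+o(1))\cA^2/v$. Differentiating the orthogonality conditions gives $\dot y=v_f+O(\norm{\vec r}_{H^1\times L^2}+e^{-y})=v+O(\cA)>0$. By continuity, all these bounds hold for every $t\geq T$. This completes the proof.\qed

\appendix
\section{Proof of Lemma \ref{modes}}
The argument is a version of Levinson's theorem on asymptotic integration. We abbreviate $\mathsf l=\ln\max(\sigma,R_1)$.

\medskip\noindent\textbf{Step 1.} (Frozen kernels.) Let
\[
K_m(\sigma;z)=\frac1{2\pi i}\int e^{-\omega z}(L_{\hat\ell(\sigma)}-\omega^2)^{-1}d\omega .
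\]
The integral is over any line $\Re\omega\in[\omega_{m+1/4}(\ell_*),\omega_{m+3/4}(\ell_*)]$, or $\Re\omega\in[\frac18,\frac34]$ if $m=0$. This is a fundamental solution of the frozen operator. By Lemma \ref{cavity}, it is $O(\mathsf l^3e^{-z\Re\omega})$ for each such line. The residue theorem gives
\[
K_0-K_m=\sum_{i\le m}\Pi_i,\qquad\Pi_i(\sigma;z)=\frac{e^{-\tilde\omega_iz}}{2\tilde\omega_i}\,\psi_i\otimes\psi_i .
\]

Relative to $\cW_m$, the kernel $K_m$ is $O(\mathsf l^3e^{-c|z|/\mathsf l^2})$ for $|z|\le\sqrt\varrho$. We cut $u$ off at distance $\sqrt\varrho/2$ from $\sigma$ and represent it with $K_m(\sigma;\cdot)$. The variation of the potential contributes a factor $O(\mathsf l^7/\varrho)$. The cutoff contributes $O(\mathsf l^3e^{-c\sqrt\varrho/\mathsf l^2})$. This proves \eqref{local}, including its uniform version, and \eqref{local} implies uniqueness.

\medskip\noindent\textbf{Step 2.} (Existence.) For $1\le i\le N+1$, we set
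\[
\Psi_i^0=e^{-\cS_i}\Big(\frac{\psi_i}{\sqrt{2\tilde\omega_i}}-\sqrt{2\tilde\omega_i}\,(L_{\hat\ell}-\tilde\omega_i^2)^{-1}\partial_\sigma\psi_i\Big),\qquad\Psi_i^*=\frac{e^{\cS_i}\psi_i}{\sqrt{2\tilde\omega_i}}.
\]
Here $\ip{\partial_\sigma\psi_i}{\psi_i}=0$, and the reduced resolvent is $O(\mathsf l^3)$ by Cauchy's formula. The terms of first order in $P\Psi_i^0$ cancel, so $P\Psi_i^0=O(\varrho^{-7/4}|e^{-\cS_i}|)$.

Let $\chi(z)$ increase from $0$ to $1$ on $[1,2]$. With $z=\sigma-\sigma'$, let $G_m^0$ be the operator with kernel
\[
K_0(\sigma';z)-\chi(z)\sum_{i\le N+1}\Pi_i(\sigma';z)+\sum_{i\le N+1}\big(\chi(z)-\mathbf 1_{i\le m}\big)\Psi_i^0(\sigma)\otimes\Psi_i^*(\sigma').
\]
We define $X_0$ by the convention $\cS_0=\sigma/4$. Let $l\in\{m,m+1\}$ and $\norm g_{X_l}\le1$.

The first two terms of the kernel equal $K_0$ for $z\le1$ and $K_{N+1}$ for $z\geq2$. Relative to $e^{-\cS_l}$, they decay in both directions at a rate $c/\mathsf l^2$. So do the terms with $i\neq l$ in the last sum. Hence
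\begin{equation}\label{G0}
G_m^0g=\Psi_l^0(\sigma)\int\big(\mathbf 1_{\sigma'<\sigma}-\mathbf 1_{l=m}\big)\ip g{\Psi_l^*}\,d\sigma'+O(\mathsf l^C\varrho^{-3/2}|e^{-\cS_l}|),
\end{equation}
and the integrand is $O(\varrho^{-3/2})$.

The kernel of $\mathcal K_m=PG_m^0-I$ has three parts.
\begin{itemize}
\item The frozen terms are multiplied by $V(\sigma)-V_0(\cdot-\hat\ell(\sigma'))=O((1+|z|)/\varrho)$.
\item The derivatives of $\chi$ multiply $\Psi_i^0\otimes\Psi_i^*-\Pi_i$ and its derivative, which are $O(\mathsf l^C/\varrho)$ for $1\le z\le2$.
\item In the last sum, $\Psi_i^0$ is replaced by $P\Psi_i^0$.
\end{itemize}
So $\mathcal K_m$ has norm $O(R_1^{-1/4})$ on both $X_m$ and $X_{m+1}$. We set $G_m=G_m^0(I+\mathcal K_m)^{-1}$. Then $\norm{G_mf}\lesssim\norm f_{X_l}|e^{-\cS_l}|$ for $l=m$ and $l=m+1$. In particular $G_mf=O(\cW_m)$.

\medskip\noindent\textbf{Step 3.} (The jump formula.) Let $g=(I+\mathcal K_m)^{-1}f$. We define
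\[
\Theta_m(f)=\int\ip g{\Psi_m^*}\,d\sigma,\qquad\Psi_m=\Psi_m^0-G_{m-1}P\Psi_m^0 .
\]
By construction, $G_mf=G_{m-1}^0g-\Theta_m(f)\Psi_m^0$. Applying $P$ gives $(I+\mathcal K_{m-1})g=f+\Theta_m(f)P\Psi_m^0$ in $X_m$. Solving for $g$ proves \eqref{jump}. Since $\norm{P\Psi_m^0}_{X_m}\lesssim R_1^{-1/4}$, the behavior of $\Psi_m$ follows from \eqref{G0}.

Finally, we conjugate $\mathcal K_m$ by the weight of $X_l$. The part of its kernel outside a large square then has uniformly small norm. So locally uniform convergence of the coefficients implies convergence in operator norm, and hence convergence of $\Theta_m(f)$ and $c_m$. All the formulas preserve holomorphic dependence on a parameter.\qed

\end{document}
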